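\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{{\mathfrak{g}}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\h}{{\mathfrak{h}}}
\newcommand{\n}{{\mathfrak{n}}}
\newcommand{\p}{{\mathfrak{p}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\begin{document}
\title[Quasiconformal maps on rigid Carnot groups]
{Prolongation and the Regularity of Quasiconformal Maps on Rigid Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The Regularity Conjecture asserts that quasiconformal maps between open subsets
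of a rigid Carnot group are smooth. By prolonging the linearised contact
equation, we reduce it to a Liouville theorem for entire maps. We deduce the
conjecture for maps of small dilatation on every rigid group, and for all
quasiconformal maps on a wide class of groups. This class includes the rigid
Iwasawa groups of all simple Lie groups and the rigid nilradicals of all their
non-maximal parabolic subgroups.
\end{abstract}
\maketitle

\section{Introduction}
A first order system that expresses every derivative of its unknowns as a smooth
function of the unknowns themselves has no rough solutions. Each continuous
solution is smooth and is fixed by its value at one point. Prolongation is the
process of bringing an overdetermined system into this closed form. Branson,
\v{C}ap, Eastwood, and Gover~\cite{bceg} showed that, for many geometric
equations, the process is governed by Lie algebra cohomology. The unknowns fill
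out a finite-dimensional representation, the system is built on a connection of
the form $\nabla+\partial$, and the unknowns are found one at a time from the
vanishing of a first cohomology.

To prolong a nonlinear equation, however, one has to differentiate it, and its
natural solutions may be too rough for that. A well-known instance occurs on
Carnot groups. Such a group is called \emph{rigid} if its contact vector fields
form a finite-dimensional space. Its quasiconformal maps solve the nonlinear
contact equation, but have only one derivative, and that only in horizontal
directions. The following is stated by Kleiner, M\"uller, and Xie~\cite{kmx1}.

\smallskip
\noindent{\bf Regularity Conjecture.} \emph{Every quasiconformal homeomorphism
between open subsets of a rigid Carnot group is smooth.}
\smallskip

The conjecture is known when every graded automorphism is a
similarity~\cite{pansu,cc}. Kleiner, M\"uller, and Xie proved a splitting
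theorem for products~\cite{kmx1} and settled the conjecture for unipotent upper
triangular matrices, with real, complex, or quaternionic entries~\cite{kmx2}.
For a general rigid group, the results known to us assume that the map is
conformal~\cite{cc} or is differentiable in all directions. Ottazzi and
Warhurst~\cite{ow} treated $C^2$ maps, and Lelmi~\cite{lelmi} treated $C^1$
maps, following work of Austin~\cite{austin} on one group.

We prove two things. The first is that, on every rigid group, the conjecture
follows from a Liouville theorem for maps of the whole group
(Theorem~\ref{local}). This implies the conjecture for all maps whose dilatation
is close to~$1$. The second is the Liouville theorem itself, for a wide class of
groups (Theorems~\ref{flags} and~\ref{general}). In particular, the conjecture
is settled for the Iwasawa groups of all simple Lie groups. For example, each
quasiconformal map between domains in the full flag manifold of split $G_2$ or
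$E_8$ is given by an element of that group. We do not prove the conjecture for
every rigid group. The cases left open are described in \S\ref{formulation} and
in the last remark.

\subsection{Two examples}
Let $\g=\g_{-2}\oplus\g_{-1}$ have step two. In a left-invariant frame, a vector
field $v=v_{-2}+v_{-1}$ is a contact field if
\begin{equation}\label{linear}
Xv_{-2}+[X,v_{-1}]=0\quad\mbox{for all }X\in\g_{-1},\end{equation}
where $X$ acts on functions as a left-invariant vector field.
\subsubsection{Example} On the Heisenberg group, (\ref{linear}) just defines
$v_{-1}$ in terms of an arbitrary function~$v_{-2}$. This group is not rigid.
\subsubsection{Example} If $\g_{-1}=\R^3$ and $\g_{-2}=\Lambda^2\R^3$, then
(\ref{linear}) consists of nine equations in six unknowns. After fifteen more
unknowns are introduced, it becomes the closed system $X\Sigma+[X,\Sigma]=0$ for
a function $\Sigma$ with values in ${\mathfrak{so}}(3,4)$. This group is rigid.

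\subsection{Discussion}
In step two, the map $x\mapsto x\exp u(x)$ is a contact map if
\begin{equation}\label{nonlinear}
Xu_{-2}+[X,u_{-1}]=\tfrac12[u_{-1},Xu_{-1}].\end{equation}
For a quasiconformal map, the factor $Xu_{-1}$ need not be small even if $u$ is.
But it does tend to zero \emph{weakly} with~$u$. So, if $u/\epsilon$ converges
\emph{strongly} as $\epsilon\to0$, then the right hand side of (\ref{nonlinear})
is negligible and the limit solves~(\ref{linear}). That equation is linear, so
we may prolong it in the sense of distributions, however rough its solution is.

Our task is therefore to extract such limits from a given map. We do so in three
ways. One is to magnify the ball on which the map is worst approximated, as in
Reshetnyak's stability theory~\cite{reshetnyak}. Another is to conjugate a group
of translations, as in~\cite{ow,lelmi}. The third is to interpolate the iterates
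of a shear map, of the kind studied by Xie~\cite{xie}.

\section{Formulation of the main results}\label{formulation}
Let $\g=\g_{-s}\oplus\cdots\oplus\g_{-1}$ be a graded real Lie algebra generated
by $V=\g_{-1}$, and let $G$ be the simply-connected Lie group. We identify $G$
with $\g$ by the exponential map, write $|\cdot|$ for a Euclidean norm, and
write $\pi:G\to V$ for the projection, which is a homomorphism. An inner product
on $V$ defines the Carnot--Carath\'eodory metric~$d$. Balls and Lipschitz
conditions refer to $d$ unless we say otherwise. We write $D_R$ for the ball of
radius $R$ about the identity~$e$, $L_x$ for left translation, $\delta_r$ for
dilation, and $Q=\sum i\dim\g_{-i}$.

Let $\Aut_0$ be the group of graded automorphisms. A map $L_x\circ A$ with
$A\in\Aut_0$ is called \emph{affine}. A quasiconformal homeomorphism $f$ has a
Pansu differential $A_f(x)\in\Aut_0$ at almost every point~\cite{pansu}. It is
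\emph{$K$-quasiconformal} if
$$\|A_f|_V\|^Q\leq K|\det A_f|\quad\mbox{almost everywhere.}$$
For $K=1$ this says that $A_f|_V$ is a similarity. We call $f$ \emph{entire} if
it maps $G$ onto~$G$.

The group $G$ is rigid if and only if the Tanaka prolongation $\hg$ of $\g$ is
finite-dimensional~\cite{tanaka,ow}. In this case $G$ is an open subset of a
homogeneous space of the Lie group $\hG=\Aut(\hg)$, as we recall in
\S\ref{algebra}. The elements of $\hG$ act by real-analytic contact maps.

The main examples come from a parabolic subalgebra $\p$ of a simple real Lie
algebra, which may have a complex structure. Such a subalgebra defines a grading
whose negative part is a Carnot algebra~$\g$, and $G$ is the open cell in the
corresponding flag manifold. Using Kostant's theorem~\cite{kostant},
Yamaguchi~\cite{yamaguchi} showed that, if $G$ is rigid, then $\hg$ is the
simple algebra we started with. If $\p$ is not maximal, rigidity fails only for
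real or complex forms of $A_\ell$ with two crossed nodes, one being an end node,
and of $C_\ell$ with just its two end nodes crossed.
\begin{theorem}\label{flags}
Suppose $G$ comes from a non-maximal parabolic subalgebra of a simple real Lie
algebra~$\hg$, and that $G$ is rigid. Then every entire quasiconformal map of
$G$ is affine. Every quasiconformal homeomorphism between connected open subsets
of the flag manifold is induced by an automorphism of~$\hg$.
\end{theorem}
\noindent This applies to the Iwasawa group of each simple Lie algebra of real
rank at least two, except for the real and complex ${\mathfrak{sl}}_3$ and
${\mathfrak{sp}}_4$, whose Iwasawa groups are not rigid. The rigid Iwasawa
groups of real rank one are those treated by Pansu~\cite{pansu}.

\subsection{Other groups}
The passage from entire maps to local ones works for every rigid group.
\begin{theorem}\label{local}
Let $G$ be rigid and $K\geq1$. Suppose that every entire $K$-quasiconformal map
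of $G$ is affine. Then there is $\epsilon>0$ such that every
$(K+\epsilon)$-quasiconformal homeomorphism between connected open subsets of
$G$ is the restriction of an element of~$\hG$.
\end{theorem}
\begin{corollary}\label{small}
For every rigid Carnot group there is $\epsilon>0$ such that all
$(1+\epsilon)$-quasiconformal homeomorphisms between its open subsets are
real-analytic. The same holds for all quasiconformal homeomorphisms with
continuous Pansu differential.
\end{corollary}
\begin{proof}
Entire $1$-quasiconformal maps are affine~\cite{cc,co}, so we may take $K=1$. If
$A_f$ is continuous, then $A_f(x)^{-1}\circ f$ is $(1+\epsilon)$-quasiconformal
near~$x$.
\end{proof}

For a subspace $W\subseteq V$, let $\h(W)$ be the subalgebra and $\n(W)$ the
ideal that it generates. Let $H(W)$ and $N(W)$ be the corresponding subgroups.
Then $G/N(W)$ is a Carnot group with first layer~$V/W$. Consider a composition
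series
\begin{equation}\label{series}0=W_0\subset W_1\subset\cdots\subset W_m=V
\end{equation}
of $V$ as an $\Aut_0$-module. We call one of its steps $W\subset W'$
\emph{exceptional} if all three of the following hold.
\begin{enumerate}
\item[(E1)] The subalgebra of $\g/\n(W)$ generated by $W'/W$ is a non-Abelian
ideal.
\item[(E2)] $W'$ is spanned by $W$ together with vectors that commute
with~$\n(W)$.
\item[(E3)] There is no inner product on $W'/W$ for which $\Aut_0$ acts by
similarities.
\end{enumerate}
\begin{theorem}\label{general}
Suppose that $G$ is rigid and that $V$ has a composition series with no
exceptional step. Then every entire quasiconformal map of $G$ is affine, and
every quasiconformal homeomorphism between connected open subsets of $G$ is the
restriction of an element of~$\hG$.
\end{theorem}
\noindent In particular, the Regularity Conjecture holds whenever $\Aut_0$ acts
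on $V$ by triangular matrices, or by block triangular matrices whose diagonal
blocks are similarities. For reducible $V$, Le~Donne and Xie~\cite{lx} had shown
that entire quasiconformal maps are bi-Lipschitz, and we shall use their
theorem.

\section{Algebraic ingredients}\label{algebra}
The Tanaka prolongation $\hg=\g\oplus\g_0\oplus\g_1\oplus\cdots$ is defined
inductively. For $k\geq0$, the space $\g_k$ consists of all linear maps
$\phi:\g\to\hg$ of degree $k$ with
\begin{equation}\label{cocycle}\phi([X,Y])=[\phi(X),Y]+[X,\phi(Y)],\end{equation}
and $[\phi,X]=\phi(X)$. It is a graded Lie algebra~\cite{tanaka}. By its
construction, the cohomology $H^1(\g,\hg)$ vanishes in non-negative degrees. In
this section we suppose that $\hg$ is finite-dimensional.

Using the left-invariant frame, regard a vector field $v$ as a $\g$-valued
function. Its Lie bracket with the left-invariant field $X$ is then $Xv+[X,v]$.
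We call a $\g$-valued distribution $v$ a \emph{contact field} if this expression
takes values in $V$ for all $X\in V$. The following is the distributional form
of Tanaka's theorem. We prove it by the procedure of~\cite{bceg}.
\begin{proposition}\label{closed}
Every contact field on a connected open subset of $G$ is the $\g$-component of
$x\mapsto\Ad_{x^{-1}}\xi$ for some $\xi\in\hg$. In particular, it is a
polynomial.
\end{proposition}
\begin{proof}
For a $\hg$-valued distribution $\Sigma$ and $X\in\g$, put
$\Phi(X)=X\Sigma+[X,\Sigma]$. This is the covariant derivative of $\Sigma$ for a
flat connection, so
$$X\Phi(Y)-Y\Phi(X)+[X,\Phi(Y)]-[Y,\Phi(X)]=\Phi([X,Y]).$$
Let $\Phi_k$ be the part of $\Phi:\g\to\hg$ of degree~$k$. In the equation for
$\Phi_k$, the first two terms involve only $\Phi_l$ with $l<k$. Hence, if these
vanish, then $\Phi_k$ satisfies~(\ref{cocycle}).

Start with $\Sigma=v$. For $k<0$, the contact condition says that $\Phi_k$
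vanishes on~$V$. Since $V$ generates~$\g$, induction gives $\Phi_k=0$ for
all~$k<0$. Now let $k\geq0$ and suppose that $\Phi_l=0$ for $l<k$. Then
$\Phi_k(X)=[\phi,X]$ for a $\g_k$-valued distribution~$\phi$. Adding $\phi$ to
$\Sigma$ removes $\Phi_k$ and otherwise changes only terms of higher degree.
After finitely many steps we reach the closed system $X\Sigma+[X,\Sigma]=0$. It
says that $\Ad_x\Sigma$ is constant.
\end{proof}

The dilations give a grading element $E\in\g_0$. A derivation $\Delta$ of $\hg$
of degree $k\neq0$ is inner, being the bracket with $-\Delta(E)/k$. A derivation
of degree zero is determined by its restriction to~$\g$, so it is inner too. The
centre is trivial. Thus the algebraic group $\hG=\Aut(\hg)$ has Lie
algebra~$\hg$.

Let $P\subset\hG$ be the stabiliser of the filtration of $\hg$ by the spaces
$\bigoplus_{i\geq j}\g_i$. Its Lie algebra is $\p=\bigoplus_{i\geq0}\g_i$. Since
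$\Ad_xE\in\p$ only for $x=e$, the map $x\mapsto\Ad_xP$ embeds $G$ as an open
subset of~$\hG/P$. The subspace $(V\oplus\p)/\p$ defines an invariant
distribution on $\hG/P$ that extends the horizontal distribution of~$G$. Graded
automorphisms of $\g$ extend to~$\hg$, so the affine maps belong to~$\hG$. The
vector field induced by $\xi\in\hg$ is the one in Proposition~\ref{closed}, and
we denote it again by~$\xi$. If it vanishes on an open set, then $\xi=0$,
because a non-zero element of $\g_k$, for $k\geq0$, has non-zero bracket
with~$V$.
\begin{lemma}\label{points}
Let $O\subset G$ be open and non-empty. An element of $\hG$ is determined by its
restriction to~$O$. If $\varphi_k\in\hG$ and $\varphi_k\to\id$ uniformly on~$O$,
then $\varphi_k\to1$ in~$\hG$. Moreover, $\varphi_k=\exp\xi_k$ for large~$k$,
with $|\xi_k|\leq C\sup_O|\varphi_k-\id|$.
\end{lemma}
\begin{proof}
An element fixing $O$ pointwise fixes the vector fields in~$\hg$, so it is the
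identity. Point stabilisers are algebraic subgroups. By the descending chain
condition, there are $x_1,\dots,x_q\in O$ with trivial common stabiliser. Orbits
of real algebraic group actions are locally closed. Therefore
$\varphi\mapsto(\varphi x_1,\dots,\varphi x_q)$ is a smooth embedding of~$\hG$,
and the remaining assertions follow.
\end{proof}

\section{Proof of the main theorems}\label{proof}
By a \emph{contact map} we shall mean a continuous map $F$ into $G$ such that,
for each $X\in V$, it takes almost every integral curve of $X$ to an absolutely
continuous horizontal curve, and $X(\pi\circ F)\in L^2_{\mathrm{loc}}$. We use
the following known facts.
\begin{enumerate}
\item[(F1)] Quasiconformal maps and their inverses are contact maps, preserve
null sets, and obey the chain rule. One has $X(\pi\circ f)=A_fX$, the Jacobian
is $|\det A_f|$, and $A_f|_V\in L^p_{\mathrm{loc}}$ for some $p>Q$. Entire ones
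are quasisymmetric~\cite{pansu,hk,hkst}.
\item[(F2)] Let $f_k$ be $K_k$-quasiconformal on $D_{R_k}$, with $R_k\to\infty$
and $K_k\to K$. After composing with left translations and dilations, a
subsequence converges locally uniformly to an entire $K$-quasiconformal map.
This follows from uniform local quasisymmetry~\cite{hk,hkst} and the lower
semicontinuity of $\int\|A_f|_V\|^Q$.
\item[(F3)] On any Carnot group other than~$\R$, entire $1$-quasiconformal maps
are affine~\cite{cc,co}.
\item[(F4)] An entire quasiconformal map that permutes the left cosets of
$H(W)$, where $0\neq W\neq V$, is bi-Lipschitz. This is the theorem on
fibre-preserving maps in~\cite{lx}, as applied there to Carnot groups.
\end{enumerate}
We also need two elementary observations. First, a horizontal curve is
determined by its initial point and its projection to~$V$. Hence two
bi-Lipschitz maps with the same Pansu differential differ by a left translation,
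and one with constant differential is affine. Secondly, if $f$ is entire and
$A_fW=W$ almost everywhere, then $f(xH(W))=f(x)H(W)$ for all~$x$. Indeed, almost
every line in a direction from $W$ is mapped into a coset. By continuity every
such line is, and the same holds for~$f^{-1}$.

\subsection*{Linearisation}
\begin{lemma}\label{limit}
Let $F_k:U\to G$ be contact maps that converge locally uniformly to the
identity, with $X(\pi\circ F_k)$ bounded in $L^2_{\mathrm{loc}}$ for each
$X\in V$. Suppose that $(F_k-\id)/\epsilon_k\to v$ in $L^2_{\mathrm{loc}}$ for
some $\epsilon_k>0$. Then $v$, regarded as a vector field in exponential
coordinates, is a contact field.
\end{lemma}
\begin{proof}
Let $X_a$ be a basis of~$V$. In exponential coordinates, the corresponding
left-invariant fields are polynomial maps $G\to\g$. Write $F=F_k=\id+u$ and let
$u^b$ be the components of~$\pi(u)$. The contact condition is
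$X_aF=\sum_b(\delta_a^b+X_au^b)\,X_b\circ F$, that is,
$$X_au-\sum_b(X_au^b)X_b=(X_a\circ F-X_a)+\sum_b(X_au^b)(X_b\circ F-X_b).$$
Divide by~$\epsilon_k$. The quotient $(X_b\circ F-X_b)/\epsilon_k$ converges
strongly in $L^2_{\mathrm{loc}}$ to the derivative $v(X_b)$ of $X_b$ along~$v$.
The function $X_au^b$ is bounded in $L^2_{\mathrm{loc}}$ and tends to zero as a
distribution, so it tends to zero weakly. The last sum therefore disappears in
the limit, leaving
$$X_av-v(X_a)=\sum_b(X_av^b)X_b.$$
Thus the Lie bracket of $X_a$ and $v$ is horizontal.
\end{proof}

\subsection*{First step}
We prove Theorem~\ref{local}. By Lemma~\ref{points}, a map on a connected open
set that agrees locally with elements of $\hG$ agrees with just one. So, if the
theorem fails, then after translating and dilating we find
$(K+1/k)$-quasiconformal maps $f_k$ on $D_k$ that agree with no element of $\hG$
near~$e$.

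Call $B=B(x,r)$ \emph{admissible} if $B(x,5r)\subseteq D_1$. For such a ball put
$f_{k,B}=f_k\circ L_x\circ\delta_r$, and define
$$e_k(B)=\inf_{\varphi\in\hG}\ \sup_{\overline D_1}
|\varphi\circ f_{k,B}-\id|,\qquad\epsilon_k=\sup_Be_k(B).$$
Here the infimum is over those $\varphi$ for which the composition takes
$\overline D_1$ into~$G$. We shall repeatedly use the fact that a continuous map
close to the identity on an open set covers any given compact subset of it.

Take any sequence of admissible balls~$B_k$. By (F2) and the hypothesis, along a
subsequence there are affine maps $a_k$ of bounded dilatation with
\begin{equation}\label{flat}
a_k\circ f_{k,B_k}\longrightarrow\id\quad\mbox{locally uniformly on }G.
\end{equation}
Hence $\epsilon_k\to0$. Also $\epsilon_k>0$. Otherwise, for $B=D_{1/5}$, there
would be $\varphi_j$ with $\varphi_j\circ f_{k,B}\to\id$ on~$D_1$. By
Lemma~\ref{points}, $\varphi_j\varphi_l^{-1}\to1$ as $j,l\to\infty$. The
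$\varphi_j$ would then have a limit point inverse to~$f_{k,B}$, contrary to the
choice of~$f_k$.

Now choose $B_k$ with $e_k(B_k)\geq\epsilon_k/2$, and choose $\varphi_k$ so that
$F_k=\varphi_k\circ f_{k,B_k}$ satisfies $|F_k-\id|\leq2\epsilon_k$
on~$\overline D_1$. Pass to a subsequence as in~(\ref{flat}). Then
$\varphi_ka_k^{-1}\to\id$ on~$D_{1/2}$, so $\varphi_ka_k^{-1}\to1$ in~$\hG$.
Consequently $F_k\to\id$ uniformly on~$D_3$, with bounded dilatation. By (F1),
the horizontal derivatives of $\pi\circ F_k$ are bounded in~$L^2(D_2)$.

We claim that $v_k=(F_k-\id)/\epsilon_k$ is relatively compact in
$C(\overline D_2)$. Fix $0<\rho\leq1/2$ and $y\in\overline D_2$, and put
$T=L_y\circ\delta_\rho$. The sub-ball of $B_k$ corresponding to $B(y,\rho)$ is
admissible, since $2+5\rho<5$. So there is $\psi_k\in\hG$ with
$|\psi_k\circ F_k\circ T-\id|\leq2\epsilon_k$ on~$\overline D_1$. On a fixed
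bounded set, $T$ has Euclidean Lipschitz constant at most~$C\rho$, with $C$
independent of $y$ and~$\rho$. Therefore
$$|T\psi_k\circ F_k-\id|\leq2C\rho\,\epsilon_k\quad\mbox{on }B(y,\rho).$$
Since $F_k\to\id$, Lemma~\ref{points} gives $(T\psi_k)^{-1}=\exp\eta_k$ with
$\eta_k\to0$. Thus, for large~$k$,
\begin{equation}\label{near}
|F_k-\exp\eta_k|\leq4C\rho\,\epsilon_k\quad\mbox{on }B(y,\rho).\end{equation}
Suppose that $F_k-\id=O(\epsilon_k)$ on some non-empty open subset
of~$B(y,\rho)$. Then (\ref{near}) and Lemma~\ref{points} give
$\eta_k=O(\epsilon_k)$, and so $F_k-\id=O(\epsilon_k)$ on all of~$B(y,\rho)$.
Cover the connected set $\overline D_2$ by finitely many such balls. Starting
from~$D_1$, we find that $\eta_k=O(\epsilon_k)$ for each of them. On each ball,
(\ref{near}) now says that $v_k$ is within $4C\rho+o(1)$ of $\eta_k/\epsilon_k$,
which is a bounded sequence in the finite-dimensional space~$\hg$. As $\rho$ is
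arbitrary, the claim follows.

Pass to a subsequence so that $v_k$ converges uniformly. By Lemma~\ref{limit}
and Proposition~\ref{closed}, its limit is some $\xi\in\hg$. But then
$$\exp(-\epsilon_k\xi)\circ F_k-\id=o(\epsilon_k)\quad\mbox{on }\overline D_1,$$
which contradicts $e_k(B_k)\geq\epsilon_k/2$. This proves Theorem~\ref{local}.

\subsection*{Second step}
For Theorems~\ref{flags} and~\ref{general} it remains to show that entire maps
are affine. We prepare three lemmas, of which the first two hold on any Carnot
group. Let $R_y$ denote right translation. If a function $\Phi$ is invariant
under right translation by $\exp\R Z$, then, as distributions,
\begin{equation}\label{poly}
(Y\Phi)\circ R_{\exp tZ}=(\Ad_{\exp tZ}Y)\Phi\quad\mbox{for }Y\in\g.
\end{equation}
The right hand side is a polynomial in $t$ of degree less than~$s$.
\begin{lemma}\label{functions}
Let $\Phi$ be a Lipschitz function on $G$ and let $X\in V$.
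\newline{\rm(1)} If $X\Phi=0$, then $\Phi$ is constant on the cosets
of~$N(\R X)$.
\newline{\rm(2)} If $t\mapsto\Phi(x\exp tX)$ is an affine function for
every~$x$, then $X\Phi$ is constant.
\end{lemma}
\begin{proof}
(1) Suppose that $Z\in\g$ and $Z\Phi=0$. For $Y\in V$, the left hand side of
(\ref{poly}) is bounded in $L^\infty$, uniformly in~$t$. The polynomial is
therefore constant, and $[Z,Y]\Phi=0$. Thus the elements of $\g$ that annihilate
$\Phi$ form an ideal.

\noindent(2) Let $\n_{-j}$ be the deepest non-zero layer of $\n(\R X)$. It is
central. Suppose $j\geq2$ and let $z\in\exp\n_{-j}$. The function
$\Phi_z=\Phi\circ R_z-\Phi$ is Lipschitz and bounded. It is affine along the
integral curves of~$X$, hence constant along them. By (1), it is invariant
under~$z$. Therefore $\Phi(xz^q)-\Phi(x)=q\Phi_z(x)$ for all $q\geq1$. Since
$d(e,z^q)=q^{1/j}d(e,z)$, this forces $\Phi_z=0$. So $\Phi$ descends to a
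Lipschitz function on $G/\exp\n_{-j}$.

Repeating this, we may assume that $X$ is central. Then
$t\,X\Phi=\Phi\circ R_{\exp tX}-\Phi$ has a Lipschitz constant independent
of~$t$, so $X\Phi$ is constant.
\end{proof}

\begin{lemma}\label{nonnormal}
Let $f$ be entire and bi-Lipschitz, with $A_fW=W$ almost everywhere. Suppose
that no non-zero $X\in W$ satisfies $[X,V]\subseteq[W,W]$. Then $A_f|_W$ is
constant.
\end{lemma}
\begin{proof}
Choose a complement $V=C\oplus W$. Write $x_C$, $x_W$, and $x_{-2}$ for the
components of $x\in G$ in $C$, $W$, and~$\g_{-2}$. The function
$$\zeta(x)=x_{-2}-\tfrac12[x_C,x_W]\ \in\ \g_{-2}/[W,W]$$
is constant on the left cosets of~$H(W)$. Along horizontal curves we have
$dx_{-2}=\frac12[\pi(x),d\pi(x)]$, and hence
$d\zeta=[x_W+\frac12x_C,dx_C]$. Put $c=f_C$, $w=f_W$, and $z=\zeta\circ f$. Then
\begin{equation}\label{zeta}
Yz=[w+\tfrac12c,Yc]\mod[W,W]\quad\mbox{for }Y\in V.\end{equation}
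As $f$ permutes the cosets of~$H(W)$, both $c$ and $z$ are constant on them. By
Lemma~\ref{functions}~(1), $c$ is invariant under the normal subgroup $N(W)$,
and therefore so is~$Yc$.

Fix $X\in W$ and $t\in\R$, and let $\Delta\Phi=\Phi\circ R_{\exp tX}-\Phi$. By
(\ref{poly}), $\Delta^s(Yz)=0$. So (\ref{zeta}) gives
$[\Delta^sw,Yc]\in[W,W]$ almost everywhere. At almost every point the vectors
$Yc$ span~$C$, because $A_f$ is invertible. Hence
$[\Delta^sw,V]\subseteq[W,W]$, and $\Delta^sw=0$ by hypothesis. By continuity
this holds everywhere, for every~$t$. Thus $w$ is a polynomial along each
integral curve of~$X$. Being Lipschitz, it is affine there. By
Lemma~\ref{functions}~(2), $A_fX=Xw$ is constant.
\end{proof}

\begin{lemma}\label{shears}
Let $G$ be rigid and let $h$ be entire and bi-Lipschitz. Suppose that
$\pi\circ h=\pi+\sigma$ up to a constant, where $\sigma$ takes values in $W$ and
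is constant on the cosets of~$N(W)$. Then $h$ is affine.
\end{lemma}
\begin{proof}
We may assume that $h(e)=e$ and $\sigma(e)=0$. If $\gamma$ is a horizontal curve
from~$e$, then $\gamma$ and $h\circ\gamma$ have the same projection to~$V/W$,
and so the same projection to~$G/N(W)$. Thus $h(x)\in xN(W)$, and it follows
that the iterates of $h$ satisfy $\pi\circ h^q=\pi+q\sigma$.

For a Lipschitz curve $\gamma$ from $e$ to~$x$ and $\tau\in\R$, let
$\gamma_\tau$ be the horizontal curve from $e$ that projects to
$(\pi+\tau\sigma)\circ\gamma$. Its end point is given by iterated integrals, so
it is a polynomial in $\tau$ of degree at most~$s$. For $\tau=q=0,1,\dots,s$
that end point is~$h^q(x)$. By interpolation, the end point depends only on $x$
and~$\tau$. Call it $h_\tau(x)$. It is a polynomial in $\tau$ whose coefficients
are continuous in~$x$.

By construction, $h_\tau$ is a contact map with $\pi\circ h_\tau=\pi+\tau\sigma$
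and $h_0=\id$. By Lemma~\ref{limit}, $\partial h_\tau/\partial\tau|_{\tau=0}$ is
a contact field. Its $V$-component is~$\sigma$, which is therefore a polynomial
by Proposition~\ref{closed}. A Lipschitz polynomial has weighted degree at most
one. Hence $A_h$ is constant.
\end{proof}

\subsection*{Third step}
We prove Theorem~\ref{general}. Let $f$ be entire and quasiconformal, with
$f(e)=e$, and write $A=A_f$. If $m=1$ in (\ref{series}), then (E1) and (E2)
hold, so (E3) fails and $f$ is affine by~(F3). So let $m\geq2$. By (F4), $f$ is
bi-Lipschitz. We show by induction on $j$ that
\begin{equation}\label{induction}
A(nx)=A(x)\mbox{ for almost every }x,\quad\mbox{for each }n\in N(W_j).
\end{equation}
This is trivial for $j=0$, and for $j=m$ it says that $f$ is affine. We may
compose $f$ with an element of $\Aut_0$ at any stage. Assume (\ref{induction})
and write $W=W_j$, $W'=W_{j+1}$, $N=N(W)$, and $\n=\n(W)$.

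\smallskip
\emph{Normalisation along~$N$.} By (\ref{induction}), $f(nx)=\theta(n)f(x)$ for
a continuous homomorphism $\theta:N\to G$. For $Z\in\n\cap\g_{-i}$ we obtain
$$f(x\exp tZ)=f(x)\exp tZ_x,\quad\mbox{where }
Z_x=\Ad_{f(x)}^{-1}\theta_*\Ad_xZ.$$
The Lipschitz condition gives $d(e,\exp tZ_x)\leq C|t|^{1/i}$ for all~$t$.
Letting $t\to0$ and $t\to\infty$ shows that $Z_x\in\g_{-i}$. For $x=e$, this
says that $\theta_*$ preserves degrees. In general, $Z_x$ is therefore
$\theta_*Z$ plus deeper terms, so $Z_x=\theta_*Z$. Thus $A|_\n=\theta_*$ almost
everywhere. After composing with $A(x_0)^{-1}$ for a typical point~$x_0$, we
have
\begin{equation}\label{normal}
A|_\n=\id\quad\mbox{and}\quad f(nx)=nf(x)\mbox{ for }n\in N.\end{equation}
In particular, $f$ induces a bi-Lipschitz map $\bar f$ of $\bar G=G/N$. Put
$\bar V=V/W$ and $\bar W=W'/W$.

\smallskip
\emph{The action of $A$ on $\bar W$ is constant.} As the step is not
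exceptional, one of the following four cases occurs.

(a) Condition (E2) fails. The vectors in $W'$ that commute with $\n$ form an
invariant subspace. As $\bar W$ is irreducible, they all lie in~$W$. For
$X\in W'$ and $Z\in\n$, (\ref{normal}) gives $[AX,Z]=A[X,Z]=[X,Z]$. So
$AX-X\in W$.

(b) $\h(\bar W)$ is not an ideal. Then the invariant subspace of those
$X\in\bar W$ with $[X,\bar V]\subseteq[\bar W,\bar W]$ is proper, hence zero.
Apply Lemma~\ref{nonnormal} to~$\bar f$.

(c) $\h(\bar W)$ is an Abelian ideal. Then $\bar W$ is central in~$\g/\n$. For
$X\in W'$ we may write $\exp(tX)x=n(t,x)\,x\exp tX$, where the commutator
$n(t,x)$ lies in~$N$. By (\ref{normal}), the uniformly bi-Lipschitz maps
$h_t=f\circ L_{\exp tX}\circ f^{-1}$ satisfy
$$h_t(f(x))=n(t,x)\,f(x\exp tX).$$
The right hand side is Lipschitz in $t$ for the Euclidean metric, locally
uniformly in~$x$, and is differentiable at $t=0$ for almost every~$x$. So
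$(h_t-\id)/t$ converges in $L^2_{\mathrm{loc}}$ as $t\to0$. By Lemma~\ref{limit}
and Proposition~\ref{closed}, the limit is a polynomial. Its $V$-component at
$f(x)$ is~$A(x)X$, which is bounded. Hence $AX$ is constant.

(d) Condition (E1) holds and (E3) fails. Then $\dim\bar W\geq2$. The map
$\bar f$ takes cosets of $H(\bar W)$ onto cosets, and is bi-Lipschitz for their
intrinsic metrics. By Fubini's theorem it is $1$-quasiconformal on almost every
coset, and hence affine there by~(F3). By continuity, $\pi\circ\bar f$ is affine
along every integral curve of each $X\in\bar W$. Apply
Lemma~\ref{functions}~(2).

\smallskip
\emph{Removal of shears.} Composing once more with some $A(x_0)^{-1}$, we may
assume that $A$ is the identity on~$\bar W$, while retaining~(\ref{normal}). Let
$u=\pi\circ f-\pi$. By (\ref{normal}), $u$ is invariant under~$N$. For
$X\in W'$ we have $Xu=AX-X\in W$. So, by Lemma~\ref{functions}~(1), $u$ is
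invariant under $N(W')$ modulo~$W$.

Let $n\in N(W')$ and put $h=f\circ L_n\circ f^{-1}$. Then
$$\pi(h(f(x)))-\pi(f(x))=\pi(n)+u(nx)-u(x).$$
The function $u(nx)-u(x)$ takes values in $W$ and is invariant under~$N$, and
$f$ permutes the cosets of~$N$. By Lemma~\ref{shears}, $h$ is affine. Thus
$A(nx)=U(n)A(x)$ almost everywhere, for a constant $U(n)\in\Aut_0$. On~$V$, the
endomorphism $U(n)-\id$ takes values in $W$ and annihilates~$W$. So $U(n)$ is
unipotent. Its powers $U(n)^q=U(n^q)$ are bounded, because $f$ is bi-Lipschitz.
Hence $U(n)=\id$, which is (\ref{induction}) for~$j+1$.

Thus every entire quasiconformal map is affine. Theorem~\ref{local}, applied for
each~$K$, completes the proof of Theorem~\ref{general}.

\subsection*{Flag manifolds}
Finally we prove Theorem~\ref{flags}. The flag manifold is a connected component
of $\hG/P$ and is covered by translates of~$G$. By Theorem~\ref{local} and
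Lemma~\ref{points}, it suffices to show that an entire quasiconformal map $f$ is
affine.

Let $S$ be the set of crossed simple restricted roots, so that $|S|\geq2$. The
algebra $\g$ is graded by ${\mathbb{Z}}^S$, and
$V=\bigoplus_{\beta\in S}W_\beta$. The $W_\beta$ are irreducible under~$\g_0$,
and they are the distinct weight spaces of the split part of its centre. Since
$\g_0$ is the Lie algebra of $\Aut_0$ by Yamaguchi's theorem, $\Aut_0$ permutes
them. For $J\subseteq S$, put $W_J=\bigoplus_{\beta\in J}W_\beta$.

If $\beta,\gamma\in S$ are joined in the Dynkin diagram by a path through
uncrossed nodes, then $[W_\beta,W_\gamma]\neq0$. The diagram is connected, so
for $\emptyset\neq J\neq S$ there is such a pair with $\beta\in J$ and
$\gamma\notin J$. By the multigrading, $[W_J,V]\not\subseteq[W_J,W_J]$. If $J$
is a single root or a single orbit of~$\Aut_0$, then $W_J$ is irreducible under
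its stabiliser in~$\Aut_0$. In either case, no non-zero $X\in W_J$ satisfies
$[X,V]\subseteq[W_J,W_J]$.

Suppose that $\Aut_0$ has more than one orbit on~$S$. By (F4) and
Lemma~\ref{nonnormal}, $A_f$ is constant on $W_J$ for each orbit~$J$, so $f$ is
affine.

Suppose instead that $\Aut_0$ is transitive on~$S$. The $W_\beta$ then have a
common dimension. If it were~$1$, then $\hg$ would be split and $\p$ would be a
Borel subalgebra. The symmetries of the Dynkin diagram would be transitive on
its nodes, so the diagram would be~$A_2$ and $G$ would be the Heisenberg group.
Hence $\dim W_\beta\geq2$. Let $\tau_x$ be the permutation of $S$ induced
by~$A_f(x)$. We claim that it is almost everywhere constant. Given this, we may
compose $f$ with an automorphism to make $\tau_x=\id$, and then apply (F4) and
Lemma~\ref{nonnormal} to each~$W_\beta$.

For the claim we use the pullback theorem of~\cite{kmx1}, in the same way as it
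is used there for products. Give the covectors dual to $\g_{-i}$ weight~$i$. Let
$\alpha$ and $\eta$ be closed homogeneous left-invariant forms, whose degrees add
up to $\dim G-1$ and whose weights add up to~$Q-1$. For a map in the Sobolev
class of~(F1), the theorem says that
\begin{equation}\label{pullback}
\int_GA_f^*\alpha\wedge d(\chi\eta)=0\quad\mbox{for all }\chi\in C_c^\infty(G).
\end{equation}
Fix a multigraded basis of~$\g$. Let $\alpha_J$ be the product of those dual
covectors that annihilate~$\h(W_J)$. It is closed, because $\h(W_J)$ is a
subalgebra and $\g$ is nilpotent. For $J_0\subseteq S$ we have
$A_f^*\alpha_{J_0}=\sum_Ja_J\alpha_J$, summed over the orbit of~$J_0$, and
$a_J(x)\neq0$ exactly when $\tau_x(J)=J_0$.

Fix $J$ in this orbit, a root $\beta\in J$, and a basis vector $X\in W_\beta$.
Let $\eta$ be the product of the covectors dual to the basis of~$\h(W_J)$, with
the one dual to $X$ omitted. It is closed, being pulled back from a form of
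codegree one on $G/N(W_{S\setminus J})\cong H(W_J)$. Any other $J'$ in the orbit
omits some $\gamma\in J$. Since $\dim W_\gamma\geq2$, the forms $\eta$ and
$\alpha_{J'}$ have a common factor. So (\ref{pullback}), with
$\alpha=\alpha_{J_0}$, reduces to $Xa_J=0$.

It follows that $\tau_x(J)$ is invariant under right translation by
$\exp W_\beta$ whenever $\beta\in J$. Taking $J=\{\beta\}$ and
$J=\{\beta,\gamma\}$, we see that $\tau_x$ itself is invariant. As the
$\exp W_\beta$ generate~$G$, this proves the claim, and with it
Theorem~\ref{flags}.

\begin{remark}
Rigidity cannot be dropped from Corollary~\ref{small}. On the Heisenberg group,
the flows of Kor\'anyi and Reimann~\cite{kr} give non-smooth quasiconformal maps
with dilatation arbitrarily close to~$1$.
\end{remark}

\begin{remark}
Lemma~\ref{limit} also lowers the regularity in Lelmi's theorem from $C^1$ to
Lipschitz. Let $f$ be a contact homeomorphism between open subsets of a rigid
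group, and suppose that it is locally bi-Lipschitz for the Euclidean metric. For
$\xi\in\g$, the lemma applies to the maps $f\circ L_{\exp t\xi}\circ f^{-1}$, by
Rademacher's theorem and dominated convergence. So $f$ carries each
right-invariant vector field to a field in~$\hg$. This expresses the derivative
of $f$ as a smooth function of $x$ and~$f(x)$. The system is closed, and $f$ is
smooth.
\end{remark}

\begin{remark}
The failure of (E3) was used only to show that the maps induced on the cosets of
$H(\bar W)$ are affine. An exceptional step is therefore harmless if all
bi-Lipschitz homeomorphisms of $H(\bar W)$ are affine. The basic case that we
leave open is that of an irreducible first layer on which $\Aut_0$ does not act
by similarities, such as the second example of the introduction. For such groups
we have Corollary~\ref{small}, and Theorem~\ref{local} reduces the full
conjecture to a statement about entire maps.
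\end{remark}

\begin{thebibliography}{99}
\bibitem{austin} A.D. Austin, \emph{The contact mappings of a flat
$(2,3,5)$-distribution}, Ann. Global Anal. Geom. {\bf 60} (2021).
\bibitem{bceg} T. Branson, A. \v{C}ap, M. Eastwood, and A.R. Gover,
\emph{Prolongations of geometric overdetermined systems}, Internat. J. Math.
{\bf 17} (2006), 641--664.
\bibitem{cc} L. Capogna and M. Cowling, \emph{Conformality and $Q$-harmonicity
in Carnot groups}, Duke Math. J. {\bf 135} (2006), 455--479.
\bibitem{co} M. Cowling and A. Ottazzi, \emph{Conformal maps of Carnot groups},
Ann. Acad. Sci. Fenn. Math. {\bf 40} (2015), 203--213.
\bibitem{hk} J. Heinonen and P. Koskela, \emph{Quasiconformal maps in metric
spaces with controlled geometry}, Acta Math. {\bf 181} (1998), 1--61.
\bibitem{hkst} J. Heinonen, P. Koskela, N. Shanmugalingam, and J.T. Tyson,
\emph{Sobolev classes of Banach space-valued functions and quasiconformal
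mappings}, J. Anal. Math. {\bf 85} (2001), 87--139.
\bibitem{kmx1} B. Kleiner, S. M\"uller, and X. Xie, \emph{Pansu pullback and
rigidity of mappings on Carnot groups}, arXiv:2004.09271.
\bibitem{kmx2} B. Kleiner, S. M\"uller, and X. Xie, \emph{Rigidity of flag
manifolds}, preprint, 2021.
\bibitem{kr} A. Kor\'anyi and H.M. Reimann, \emph{Foundations for the theory of
quasiconformal mappings on the Heisenberg group}, Adv. Math. {\bf 111} (1995),
1--87.
\bibitem{kostant} B. Kostant, \emph{Lie algebra cohomology and the generalized
Borel--Weil theorem}, Ann. of Math. {\bf 74} (1961), 329--387.
\bibitem{lx} E. Le Donne and X. Xie, \emph{Rigidity of fiber-preserving
quasisymmetric maps}, Rev. Mat. Iberoam. {\bf 32} (2016), 1407--1422.
\bibitem{lelmi} J. Lelmi, \emph{On the smoothness of $C^1$-contact maps between
Carnot groups in the rigid case}, preprint, 2020.
\bibitem{ow} A. Ottazzi and B. Warhurst, \emph{Contact and $1$-quasiconformal
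maps on Carnot groups}, J. Lie Theory {\bf 21} (2011), 787--811.
\bibitem{pansu} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et
quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math.
{\bf 129} (1989), 1--60.
\bibitem{reshetnyak} Yu.G. Reshetnyak, \emph{Stability Theorems in Geometry and
Analysis}, Kluwer, 1994.
\bibitem{tanaka} N. Tanaka, \emph{On differential systems, graded Lie algebras
and pseudo-groups}, J. Math. Kyoto Univ. {\bf 10} (1970), 1--82.
\bibitem{xie} X. Xie, \emph{Quasi-conformal maps on model filiform groups},
Michigan Math. J. {\bf 64} (2015), 169--202.
\bibitem{yamaguchi} K. Yamaguchi, \emph{Differential systems associated with
simple graded Lie algebras}, Adv. Stud. Pure Math. {\bf 22} (1993), 413--494.
\end{thebibliography}
\end{document}
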